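\documentclass[10pt, oneside]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newcommand{\Irrep}{\mathrm{Irrep}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\cov}{\mathrm{cov}}
\newcommand{\rank}{\mathrm{rank}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\HH}{\mathsf{H}}
\newcommand{\II}{\mathsf{I}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}

\title{Tensor Product Growth and Covering in Arbitrary Finite Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent For a finite simple group $G$, dimension counting predicts which tensor power of a representation first contains every irreducible. This was conjectured by Liebeck, Shalev and Tiep and is now a theorem. We extend it to all finite groups. The only obstructions to covering are dimension counting on a normal subgroup and slow covering on an abelian normal subgroup, up to a factor $(\log\log|G|)^2$ which is best possible. We also prove a product theorem for representations of arbitrary finite groups, with polynomial bounds.
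\end{abstract}

\section{Introduction}

If $V$ is a faithful complex representation of a finite group $G$, then every irreducible representation occurs in some tensor power of $V$. A basic question is how many tensor factors are needed. It is dual to asking for the diameter of a Cayley graph, and like that problem it is tied to the growth of a single product. We say that a representation \emph{covers} $\Irrep(G)$ if it contains every irreducible.

Sellke \cite{TQR} studied covering in arbitrary finite groups at the largest scale. In analogy with the quasi-random groups of Gowers \cite{Gowers}, he characterized the groups in which any three representations of Plancherel measure $\Omega(1)$ tensor to cover $\Irrep(G)$. The obstructions turn out to be certain normal subgroups. He pointed out that his method does not address growth at small scales. At those scales the known theory is concerned with simple groups and their close relatives. Its central result was conjectured by Liebeck, Shalev and Tiep \cite{LST1}.

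\begin{thm}[\cite{LST1,SellkeSn,LST2,LT}]\label{thm:simple}
Let $G$ be a non-abelian finite simple group, or $S_n$ with $n\geq5$. If $V$ is irreducible and $\dim V>1$, then $V^{\otimes t}$ covers $\Irrep(G)$ for all $t\geq C\frac{\log|G|}{\log\dim V}$, where $C$ is an absolute constant.
\end{thm}

In this paper we treat all finite groups and all faithful representations. Again the obstructions come from normal subgroups.

\begin{defn}
For a faithful $G$-representation $V$, let $\cov(V)$ be the least $n$ such that $(1\oplus V)^{\otimes n}$ covers $\Irrep(G)$. This is the diameter of the McKay graph of $V$. For $N\leq G$, let $b(N)$ be the largest dimension of an irreducible $N$-representation, and let $d_N(V)$ be the largest dimension of an irreducible constituent of $V|_N$. Set
\[
\beta(V)=\max_{\substack{N\trianglelefteq G\\ N\text{ non-abelian}}}\frac{\log b(N)}{\log d_N(V)},
\qquad
\gamma(V)=\max_{\substack{A\trianglelefteq G\\ A\text{ abelian}}}\cov(V|_A),
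\]
with $\beta(V)=0$ when $G$ is abelian.
\end{defn}

A representation covering $\Irrep(G)$ also covers $\Irrep(N)$ for each subgroup $N$. Moreover the $N$-constituents of $(1\oplus V)^{\otimes n}$ have dimension at most $d_N(V)^n$. Hence $\beta(V)$ and $\gamma(V)$ are both lower bounds for $\cov(V)$. Note that $\cov(V|_A)$ is just the diameter of a directed Cayley graph on the abelian group of characters of $A$. Our main result is that there are essentially no other obstructions.

\begin{thm}\label{thm:cover}
There is an absolute constant $C$ such that every faithful representation $V$ of every finite group $G$ satisfies
\[
\max\big(\beta(V),\gamma(V)\big)\ \leq\ \cov(V)\ \leq\ 2\gamma(V)+C\,\beta(V)\,(\log\log 3|G|)^2 .
\]
\end{thm}

The factor $(\log\log|G|)^2$ is absent for simple groups, but in general it is of the correct order (Proposition~\ref{prop:sharp}). One consequence is a dual form of Babai's diameter conjecture for all groups without non-trivial abelian normal subgroups. In such a group every connected McKay graph has diameter $O(\log|G|\,(\log\log|G|)^2)$.

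Our second result describes when a single tensor product fails to grow. As in \cite{LaST}, we write $|V|$ for the sum of $(\dim\lambda)^2$ over the distinct irreducible constituents $\lambda$ of $V$. Thus $|V|/|G|$ is the Plancherel measure used in \cite{TQR}.

\begin{thm}\label{thm:growth}
For each $\varepsilon>0$ there is $C(\varepsilon)$ with the following property. Let $V,W$ be non-zero representations of a finite group $G$ with $|V\otimes W|\leq\kappa|V|$. Then there is a normal subgroup $N\trianglelefteq G$ with
\[
|G:N|\leq|V|^{1+\varepsilon}\qquad\text{and}\qquad d_N(W)\leq\kappa^{C(\varepsilon)}.
\]
\end{thm}

The model case is that $V$ is the regular representation of $G/N$, where $|V\otimes W|/|V|$ equals the size of $W|_N$. One cannot replace $d_N(W)$ by this size, as intervals of characters of $\mathbb Z/p\mathbb Z$ show. If $G$ is simple and $|V|\leq|G|^{1-\delta}$, then for small $\varepsilon$ we must have $N=G$, so $|V\otimes W|\geq d_G(W)^{c(\delta)}|V|$. Growth theorems of this kind were proved for quasisimple groups of Lie type by Larsen, Shalev and Tiep \cite{LaST}.

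Both theorems rest on the principle that a bounded tensor power of any irreducible representation is as useful as a large permutation representation. For solvable groups it takes a concrete form.

\begin{thm}\label{thm:solvable}
If $V$ is an irreducible representation of a finite solvable group, then $V^{\otimes4}$ has a subrepresentation induced from a subgroup of index at least $(\dim V)^{1/3}$.
\end{thm}

For general groups we prove a version in terms of entropy, Theorem~\ref{thm:probe}. We regard $g\in G$ as unknown, and a vector $g\psi$ as an observation of $g$. Tensor products then correspond to repeated observations, and covering corresponds to recovering $g$. Theorem~\ref{thm:probe} lets us exchange each such observation for a coset $gK$ of a random subgroup $K$. In Section~\ref{sec:intersect} we show that intersections of these subgroups shrink as fast as the normal subgroups of $G$ allow. Theorems~\ref{thm:cover} and~\ref{thm:growth} are deduced in Sections~\ref{sec:cover} and~\ref{sec:growth}. They depend on the classification of finite simple groups, on the character bound of Larsen and Tiep \cite{LT}, and on the $S_n$ case of Theorem~\ref{thm:simple}, due to Sellke \cite{SellkeSn}.

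\subsection{Preliminaries}

All representations are finite-dimensional and unitary. Logarithms are natural, and implied constants are absolute.

Let $g$ be a random element of $G$. \emph{Side information} about $g$ means a finite-dimensional quantum system $Q$ whose density matrix depends on $g$. Given $g$, distinct systems are in the tensor product of their states. Classical functions of $g$, such as a coset $gK$, are a special case. We write $\HH$ and $\II$ for von Neumann entropy and mutual information. If $\psi$ is a unit vector in a projective representation of $G$, then $B_\psi$ denotes a fresh system in the pure state $g\psi$. We use only the following standard facts \cite{Wilde}.

\begin{enumerate}[label=(E\arabic*)]
\item\label{E1} The chain rule and the data processing inequality hold. For classical $x$, the entropy $\HH(x|Q)$ is non-negative, and it cannot increase when $Q$ is enlarged.
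\item\label{E2} $\II(g;B_\psi|Q)=\HH(B_\psi|Q)$. Hence $\II(g;B_\psi|Q)\leq\II(g;B_\psi|Q')$ whenever $Q'$ can be prepared from $Q$. In particular, given $Q$, $n$ copies of $B_\psi$ carry at most $n\,\II(g;B_\psi|Q)$ information about $g$.
\item\label{E3} If the state of $Q$ is pure for each $g$, then $\II(g;Q)$ is the entropy of the average state. It is at most the logarithm of the dimension spanned by these states.
\end{enumerate}

Random subgroups and random vectors are always independent of $g$ and $Q$. Expectations over them are taken outside the entropy.

\section{Finding Subgroups in Tensor Powers}\label{sec:probe}

\begin{defn}
Let $W$ be a projective representation of $G$. A \emph{probe} in $W$ is a unit vector $\psi\in W$ together with a random subgroup $K\leq G$ such that
\begin{equation}\label{eq:probe}
\HH(g\,|\,Q,B_\psi)\leq\E\,\HH(g\,|\,Q,gK)
\end{equation}
for every random $g\in G$ and all side information $Q$. Equivalently, $\II(g;B_\psi|Q)\geq\E\,\HH(gK|Q)$. The \emph{strength} of the probe is $\E\log|G:K|$.
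\end{defn}

This section is devoted to the following result.

\begin{thm}\label{thm:probe}
There are absolute constants $c>0$ and $C\in\mathbb N$ such that for every irreducible projective representation $V$ of a finite group, $V^{\otimes C}$ contains a probe of strength at least $c\log\dim V$.
\end{thm}

A probe for a quotient of $G$ pulls back to a probe for $G$ of the same strength. A \emph{block} in $W$ is a non-zero subspace whose $G$-translates are pairwise equal or orthogonal. Its \emph{index} is the index of its stabilizer. The translates of a block span an induced representation. If $X$ is a block in $W$, then $X\otimes W'$ is a block in $W\otimes W'$ of the same index.

\begin{lem}\label{lem:rules}
\begin{enumerate}[label=(\alph*)]
\item If $X$ is a block with stabilizer $G_1$, then any probe for $G_1$ in $X$ is a probe for $G$. Its strength increases by $\log|G:G_1|$.
\item If $(\psi,K)$ and $(\psi',K')$ are probes with $K,K'$ independent, then $(\psi\otimes\psi',K\cap K')$ is a probe.
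\end{enumerate}
\end{lem}

\begin{proof}
For (a), measuring which translate of $X$ contains $g\psi$ reveals $gG_1$ and does not disturb the state. Conditionally on $gG_1=sG_1$, apply \eqref{eq:probe} to $s^{-1}g\in G_1$. For (b), apply \eqref{eq:probe} twice.
\end{proof}

We will argue by induction using a minimal normal subgroup. The next two subsections treat the cases in which this subgroup acts irreducibly.

\subsection{Abelian minimal normal subgroups}

\begin{lem}\label{lem:abelian}
Let $V$ be a projective representation of $G$. Suppose $L\trianglelefteq G$ is an elementary abelian $p$-group which acts irreducibly on $V$ and embeds in $PU(V)$. Then $V^{\otimes4}$ contains a block of index at least $\sqrt{\dim V}$.
\end{lem}

\begin{proof}
Commutators define a $G$-invariant symplectic form on $L$, and $|L|=p^{2n}$ where $\dim V=p^n$. Give $L^k$ the sum of these forms. The operators on $V^{\otimes k}$ coming from an isotropic subspace $E\leq L^k$ commute. Their joint eigenspaces form an affine space over $E^*$, on which $L^k$ acts transitively by translations through the pairing with $E$. Any element of $G$ preserving $E$ acts affinely on this space, with linear part its action on $E^*$.

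Choose a non-zero $a\in\mathbb F_p^3$ with $\sum a_i^2=0$. Then $E=\{(a_1x,a_2x,a_3x):x\in L\}$ is isotropic and $G$-invariant. Its eigenspaces are blocks in $V^{\otimes3}$, and they form an affine space $\Xi$ over $L^*$. If $\sum a_i\neq0$, then $L$ is transitive on $\Xi$ and we are done. So assume $\sum a_i=0$, in which case $L$ acts trivially on $\Xi$.

Choose $\xi\in\Xi$ uniformly, and then $g$ uniformly in the stabilizer $G_\xi$. The fixed points of $g$ form an affine subspace of codimension $\rank(g-1)$, where the rank is computed on $L$. Therefore
\[
\log|\Xi|+\E\log|G_\xi|=\HH(\xi,g)\leq\log|G|+\log|\Xi|-\E\,\rank(g-1)\log p .
\]
Hence we may fix $\xi$ such that the average $r$ of $\rank(g-1)$ over $g\in G_\xi$ satisfies $p^r\leq\iota:=|G:G_\xi|$.

For subspaces of $L$ write $\partial(R,R')=2\dim(R+R')-\dim R-\dim R'$. Fix a Lagrangian subspace $\Lambda$ and set $f(R)=\E_{g\in G_\xi}\partial(R,g\Lambda)$. This function is $G_\xi$-invariant and submodular, so the sum of all its minimizers is a $G_\xi$-invariant minimizer $R$. Then
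\[
\partial(R,\Lambda)=f(R)\leq f(\Lambda)\leq2r.
\]
Thus $R\cap\Lambda$ has codimension $i$ in $R$ and $j$ in $\Lambda$, where $i+j\leq2r$. As $R\cap\Lambda$ is isotropic, its vectors orthogonal to $R$ have codimension at most $i$ in it. So the $G_\xi$-invariant isotropic subspace $R\cap R^\perp$ has dimension at least $n-2r$.

Let $Y\subseteq V$ be an eigenspace of $R\cap R^\perp$. Since $L\leq G_\xi$, it is a block for $G_\xi$ of index $|R\cap R^\perp|$. Then $\xi\otimes Y$ is a block for $G$, of index at least $\max(\iota,\iota p^{n-2r})\geq\max(\iota,p^n/\iota)\geq p^{n/2}$.
\end{proof}

\subsection{Non-abelian minimal normal subgroups}

\begin{lem}\label{lem:almostsimple}
There are absolute constants $c>0$ and $C$ with the following property. Let $T\leq PU(U)$ be finite, let $S\trianglelefteq T$ be non-abelian simple and irreducible on $U$, and put $u=\dim U$. Then one of the following holds.
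\begin{enumerate}[label=(\roman*)]
\item $U^{\otimes C}$ contains a block for $T$ having at least $u^c$ translates under $S$.
\item Some unit vector $\psi\in U^{\otimes C}$ satisfies $\II(t;B_\psi|Q)\geq\frac{\log u}{4\log|S|}\HH(t|Q)$ for every random $t\in T$ and all $Q$.
\end{enumerate}
\end{lem}

\begin{proof}
Both alternatives persist when $C$ increases. Since $S$ is perfect, an operator commuting with it projectively commutes with it exactly, and so is scalar. Thus $T\leq\mathrm{Aut}(S)$. For large alternating groups we prove (i) in Appendix~\ref{app}. By the classification, we may now assume that $S$ is of Lie type or of bounded order, and we prove (ii).

Let $a(t)=|\mathrm{tr}\,t|/u$ and $n=\lceil\log|S|/\log u\rceil\leq2\log|S|/\log u$. We claim that for large $C$,
\begin{equation}\label{eq:charsum}
\sum_{t\in T\setminus\{1\}}a(t)^{Cn}\leq\frac1{10}.
\end{equation}
For $S$ of bounded order there are finitely many pairs $(T,U)$, and the claim is clear. Otherwise we use \cite[Theorem A]{LT}. It states that irreducible characters of quasisimple groups $\tilde S$ of Lie type satisfy $|\chi(x)|\leq\chi(1)^{1-c'\log|x^{\tilde S}|/\log|\tilde S|}$ for an absolute $c'>0$. Hence $a(s)^n\leq|s^S|^{-\Omega(1)}$ for $s\in S$. Also $S$ has $m^{O(1)}$ classes of size at most $m$. In large rank this follows from \cite[Proposition 2.1]{LSS}, and in bounded rank all non-trivial classes have size $|S|^{\Omega(1)}$. So for a large absolute integer $C_1$, the function $f=a^{2C_1n}$ has sum at most $2$ on $S$.

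Now $f$ is a non-negative positive definite class function on $T$. Its sum on each coset of $S$ is therefore at most $2$ as well. It follows that $f(t)\leq2/|t^S|\leq2/P$ for $t\neq1$, where $P\geq5$ is the least index of a proper subgroup of $S$. As $|\mathrm{Out}(S)|\leq P$ by \cite[Lemma 2.7]{AG}, we get $\sum_{t\neq1}f(t)^k\leq2P(2/P)^{k-1}$. Taking $k$ large proves \eqref{eq:charsum}.

Let $D=u^C$. We have $|T|\leq|S|^2$, and $\log|S|\leq u^{O(1)}$ by Schur's bound in Jordan's theorem. So for large $C$ we have $n\leq D^{1/6}$. Also, concentration on the sphere and a union bound give a unit vector $\psi\in U^{\otimes C}$ with
\[
|\langle t\psi,\psi\rangle|\leq a(t)^C+D^{-1/3}\qquad\text{for all }t\in T.
\]
If $a(t)^C\geq D^{-1/6}$, the $n$-th power of the right side is at most $e\,a(t)^{Cn}$. Otherwise it is at most $(2D^{-1/6})^n\leq|S|^{-4}$. Hence $\sum_{t\neq1}|\langle t\psi,\psi\rangle|^n\leq\frac12$.

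The Gram matrix of the vectors $(t\psi)^{\otimes n}$ is therefore at least half the identity. So there is an isometry taking them to vectors $2^{-1/2}e_t\oplus w_t$ with the $e_t$ orthonormal. This gives a measurement on $n$ copies of $B_\psi$ which outputs $t$ with probability $\frac12$ and otherwise reports failure. By \ref{E1} and \ref{E2}, $n\,\II(t;B_\psi|Q)\geq\frac12\HH(t|Q)$.
\end{proof}

\begin{lem}\label{lem:nonabelian}
Let $V$ be a projective representation of $G$. Suppose a non-abelian minimal normal subgroup $L\trianglelefteq G$ acts irreducibly on $V$ and embeds in $PU(V)$. Then $V^{\otimes C}$ contains a probe $(\psi,K)$ with $\E\log|L:L\cap K|\geq c\log\dim V$, where $c>0$ and $C$ are absolute.
\end{lem}

\begin{proof}
Write $L=S^m$. Then $V$ is a tensor product of $m$ irreducible projective representations of the factors, and $G$ permutes these transitively. Use elements of $G$ to identify them all with the first one, $U$. Let $T\leq PU(U)$ be the image of the normalizer of the first factor. Then $G$ acts on $V=U^{\otimes m}$ through a homomorphism $g\mapsto(t_1,\dots,t_m;\sigma)$ to $T\wr S_m$. Apply Lemma~\ref{lem:almostsimple}.

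In case (i), let $X$ be the block. Then $X^{\otimes m}$ is a block for $G$ with at least $u^{cm}$ translates under $L$. By Lemma~\ref{lem:rules}(a), any unit vector in it forms a probe together with the stabilizer of the block.

In case (ii), use the vector $\psi^{\otimes m}$. Up to phase, $g\psi^{\otimes m}=\bigotimes_jt_j\psi$. Call the $m$ factor systems $B_1,\dots,B_m$, and let $\lambda=\frac{\log u}{4\log|S|}$. The chain rule and \ref{E2} give
\[
\II(g;B_1,\dots,B_m|Q)\geq\sum_j\II(t_j;B_j|Q,t_1,\dots,t_{j-1})\geq\lambda\,\HH(t_1,\dots,t_m|Q).
\]
The tuple $(t_1,\dots,t_m)$ is the image under $g$ of $(1,\dots,1)$ in the product action on $T^m$. Knowing it is the same as knowing $gK_0$, where $K_0$ is the stabilizer of that point. Let $K=K_0$ with probability $\lambda$, and $K=G$ otherwise. This gives a probe. Since $L\cap K_0=1$, we have $\E\log|L:L\cap K|=\lambda m\log|S|=\frac14\log\dim V$.
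\end{proof}

\subsection{The induction}

\begin{proof}[Proof of Theorems~\ref{thm:probe} and~\ref{thm:solvable}]
Take $c\leq\frac13$ and $C\geq4$ as in Lemma~\ref{lem:nonabelian}, and induct on $\dim V$. The case $\dim V=1$ is trivial. Otherwise replace $G$ by its image in $PU(V)$, and let $L$ be a minimal normal subgroup. We apply Clifford theory to the preimage of $L$ in a central extension.

Suppose first that $V|_L$ is not isotypic. An isotypic component $V_1$ is a block of index $\dim V/\dim V_1$, and its stabilizer acts on it irreducibly. The subspace $V_1^{\otimes C}$ is a block with the same stabilizer. The result follows from the inductive hypothesis and Lemma~\ref{lem:rules}(a).

Otherwise $V=V_1\otimes V_2$ as projective representations of $G$. Here $L$ acts irreducibly on $V_1$ and embeds in $PU(V_1)$, while $V_2$ is an irreducible projective representation of $G/L$. Write $d_i=\dim V_i$, so that $d_1>1$.

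If $L$ is abelian, Lemma~\ref{lem:abelian} gives a block $X\subseteq V_1^{\otimes C}$ whose stabilizer $G_1$ has index $\iota\geq\sqrt{d_1}$. Let $U\subseteq V_2$ be irreducible for $G_1$. It has at most $\iota$ translates and they span $V_2$, so $\dim U\geq d_2/\iota$. By induction $U^{\otimes C}$ contains a probe for $G_1$ of strength at least $c\log(d_2/\iota)$. Tensor its vector with any unit vector of $X$, and apply Lemma~\ref{lem:rules}(a) to the block $X\otimes V_2^{\otimes C}$. We obtain a probe for $G$ of strength at least
\[
(1-c)\log\iota+c\log d_2\geq c\log(d_1d_2).
\]

If $L$ is non-abelian, take $(\psi,K)$ in $V_1^{\otimes C}$ from Lemma~\ref{lem:nonabelian}. By induction take $(\psi',K')$ in $V_2^{\otimes C}$ with $K'\geq L$. Since $|G:K\cap K'|\geq|G:K'|\cdot|L:L\cap K|$, Lemma~\ref{lem:rules}(b) completes the proof of Theorem~\ref{thm:probe}.

If $G$ is solvable, the last case never occurs, and we may take $c=\frac13$ and $C=4$. A block for the stabilizer of a block $X$, if contained in $X$, is a block for $G$. So the same induction produces a block of index at least $(\dim V)^{1/3}$. This is Theorem~\ref{thm:solvable}.
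\end{proof}

From now on $c_0$ and $C_0$ denote the constants of Theorem~\ref{thm:probe}. A random subgroup is \emph{$G$-invariant} if its law is invariant under conjugation by $G$. We will use the theorem in the following form.

\begin{cor}\label{cor:probe}
Let $V\neq0$ be a $G$-representation, and let $A\leq N$ be normal subgroups of $G$ with $A$ abelian. There are a random unit vector $\psi\in V^{\otimes C_0}$ and a $G$-invariant random subgroup $K$ with $A\leq K\leq N$ such that
\[
\E\log|N:K|\geq c_0\log d_N(V),
\]
and such that $\E\,\HH(g|Q,B_\psi)\leq\E\,\HH(g|Q,gK)$ whenever $Q$ includes $gN$.
\end{cor}

\begin{proof}
Take a largest irreducible constituent of $V|_N$, and an $A$-isotypic component $V_1$ of it. This is a block for $N$ of index $d_N(V)/\dim V_1$. If $N_1$ is its stabilizer, then $V_1$ is an irreducible projective representation of $N_1/A$. Theorem~\ref{thm:probe} and Lemma~\ref{lem:rules}(a) give a probe $(\psi_1,K_1)$ for $N$ of the required strength, with $K_1\geq A$. For each $x\in G$, the pair $(x\psi_1,xK_1x^{-1})$ is also a probe for $N$. Choose $x$ uniformly. Conditionally on $gN=sN$, apply \eqref{eq:probe} to $s^{-1}g$.
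\end{proof}

\section{Intersections of Random Subgroups}\label{sec:intersect}

Here we show that the subgroups least affected by intersection with an invariant random subgroup are normal. The proof passes from two extremizers to their product and its fibers. This device is familiar from \cite{GengNair} and \cite{GGMT}. For point stabilizers in $S_n$, a sharp entropy inequality of the same kind was proved by Bristiel and Caputo \cite{BC}.

\begin{lem}\label{lem:normal}
Let $N\trianglelefteq G$ and let $K$ be a $G$-invariant random subgroup of $N$. Suppose that $\E\log|M\cap K|\leq\mu\log|M|$ for every $M\leq N$ which is normal in $G$. Then the same inequality holds for every subgroup $M\leq N$.
\end{lem}

\begin{proof}
For an $N$-valued random variable $X$ independent of $K$, set
\[
F(X)=\HH(X\,|\,K,XK)-\mu\,\HH(X).
\]
If $X$ is uniform on a subgroup $M$, then $F(X)=\E\log|M\cap K|-\mu\log|M|$. By compactness $F$ has a maximum. It suffices to show that it is attained by the uniform measure on a normal subgroup of $G$.

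Let $X,Y,K$ be independent, and put $Z=XY$ and $K'=YKY^{-1}$. Then $K'$ is determined by $YK$, has the same law as $K$, and is independent of $X$. Given $YK$, knowing $ZK$ is equivalent to knowing $XK'$. Hence
\[
\HH(X,Y\,|\,K,YK,ZK)=\HH(Y\,|\,K,YK)+\HH(X\,|\,K',XK').
\]
Since $(X,Y)$ and $(Z,Y)$ determine each other, the left side is at most $\HH(Z\,|\,K,ZK)+\HH(Y\,|\,Z,K,YK)$. Also $\HH(X)+\HH(Y)=\HH(Z)+\HH(Y|Z)$. Therefore
\[
F(X)+F(Y)\leq F(Z)+\E_zF(Y|Z=z).
\]
So a product of independent maximizers is a maximizer.

Left translates and $G$-conjugates of maximizers are also maximizers. Take a maximizer whose support contains $1$, and multiply independent copies of all its $G$-conjugates. The result is a maximizer whose support contains $1$ and generates a normal subgroup of $G$. Its convolution powers are maximizers, and they converge to the uniform measure on this subgroup.
\end{proof}

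\begin{lem}\label{lem:shrink}
Let $N\trianglelefteq G$, and let $K_1,\dots,K_s$ be independent $G$-invariant random subgroups of $N$. Suppose $\rho\geq0$ satisfies
\[
\sum_j\E\log|M:M\cap K_j|\geq\rho\log|M|
\]
for all $M\leq N$ normal in $G$. Let $J$ be the intersection of $t$ independent copies of each $K_j$. Then $\E\log|J|\leq(1+\rho)^{-t}\log|N|$.
\end{lem}

\begin{proof}
Lemma~\ref{lem:normal}, applied to $K_j$ with $j$ uniformly random, extends the hypothesis to all subgroups of $N$. Fix $M_0\leq N$, put $M_j=M_{j-1}\cap K_j$, and let $K_j'$ be a fresh copy of $K_j$. As $M_s\leq M_{j-1}$,
\[
\E\log|M_{j-1}:M_j|=\E\log|M_{j-1}:M_{j-1}\cap K_j'|\geq\E\log|M_s:M_s\cap K_j'|.
\]
Summing over $j$ gives $\log|M_0|\geq(1+\rho)\E\log|M_s|$. Now iterate $t$ times.
\end{proof}

We will apply this to sections. Suppose $N'\leq M\leq N$ are normal in $G$, and let $\bar K$ be the image of $K\cap N$ in $N/N'$. Writing $\bar M=M/N'$, we have
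\begin{equation}\label{eq:section}
\log|\bar M:\bar M\cap\bar K|=\log|M:M\cap K|-\log|N':N'\cap K|.
\end{equation}

\section{Covering \texorpdfstring{$\Irrep(G)$}{Irrep(G)}}\label{sec:cover}

We need two known facts. First, if $|W|>|G|/2$ then $W\otimes W$ covers $\Irrep(G)$; see \cite{SellkeSn} or \cite[Theorem 2.1]{TQR}. Second, every finite group $N$ has a characteristic abelian subgroup of index at most $b(N)^{16}$. Indeed $N$ has an abelian subgroup of index at most $b(N)^8$ by \cite{CHMN}, and \cite{CD} provides a characteristic one at the cost of squaring the index.

The next lemma finds $O(\beta(V))$ probes which together halve $\log b(N)$. We say that \emph{a probe is taken at $M$} when it is supplied by Corollary~\ref{cor:probe} for the normal subgroup $M$.

\begin{lem}\label{lem:round}
Let $V$ be faithful and let $N\trianglelefteq G$ be non-abelian. There are normal subgroups $N=M_1\geq M_2\geq\dots\geq M_{s+1}$ of $G$, and probes $(\psi_i,K_i)$ taken at $M_i$ for $i\leq s$, such that:
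\begin{enumerate}[label=(\alph*)]
\item $s=O(\beta(V))$ and $b(M_{s+1})\leq\sqrt{b(N)}$.
\item If $J$ is the intersection of $t\geq1$ independent copies of each of $K_1,\dots,K_i$, then
\[
\E\log|JM_{i+1}:M_{i+1}|\leq2^{-t}\log|M_i:M_{i+1}|.
\]
\end{enumerate}
\end{lem}

\begin{proof}
Let $A$ be a characteristic abelian subgroup of $N$ with $\ell:=\log|N:A|\leq16\log b(N)$. Suppose $M_i\geq A$ has been constructed. If $b(M_i)\leq\sqrt{b(N)}$, stop. Otherwise take a probe at $M_i$ with $K_i\geq A$, and put $f_i(M)=\E\log|M:M\cap K_i|$. As $M_i$ is non-abelian, the definition of $\beta(V)$ gives
\begin{equation}\label{eq:gain}
f_i(M_i)\geq c_0\log d_{M_i}(V)\geq\frac{c_0\log b(N)}{2\beta(V)}.
\end{equation}
Among normal subgroups $M$ of $G$ with $A\leq M\leq M_i$, let $M_{i+1}$ minimize
\[
\log|N:M|+\sum_{j\leq i}f_j(M).
\]
Call the minimum $\Phi_i$, and put $\Phi_0=0$.

Testing with $M=A$ gives $\Phi_i\leq\ell$. Since $M_{i+1}$ was a candidate in the previous minimization, $\Phi_i\geq\Phi_{i-1}+f_i(M_{i+1})$. By \eqref{eq:section},
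\[
f_i(M_i)\leq f_i(M_{i+1})+\log|M_i:M_{i+1}|\leq\Phi_i-\Phi_{i-1}+\log|M_i:M_{i+1}|.
\]
Thus $\sum_if_i(M_i)\leq2\ell$. By \eqref{eq:gain}, the process stops after at most $64\beta(V)/c_0$ steps. This proves (a).

Minimality also gives $\sum_{j\leq i}\big(f_j(M)-f_j(M_{i+1})\big)\geq\log|M:M_{i+1}|$ for every $M\trianglelefteq G$ between $M_{i+1}$ and $M_i$. By \eqref{eq:section}, this is the hypothesis of Lemma~\ref{lem:shrink} with $\rho=1$, for the images of the $K_j\cap M_i$ in $M_i/M_{i+1}$. Since $J\leq M_i$, that lemma gives (b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cover}]
Only the upper bound remains. Apply Lemma~\ref{lem:round} repeatedly, starting from $G$, until an abelian normal subgroup is reached. This takes $O(\log\log3|G|)$ rounds. Concatenating them gives a chain $G=M_1\geq\dots\geq M_{s+1}$ with $M_{s+1}$ abelian, and probes $(\psi_i,K_i)$, where $s=O(\beta(V)\log\log3|G|)$. Choose $t=O(\log\log3|G|)$ with $t\geq1$ and $2^{-t}\log|G|\leq\frac12$.

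Let $g\in G$ be uniform. Let $\mathbf B_i$ consist of $t$ systems $B_\psi$, for independent copies $\psi$ of $\psi_i$. Let $J_i$ be the intersection of $t$ independent copies of each of $K_1,\dots,K_i$, with $J_0=G$.

The representation $(1\oplus V)^{\otimes\gamma(V)}$ contains every character of $M_{s+1}$. So it contains a unit vector whose $M_{s+1}$-translates are orthonormal. Let $B_*$ be the corresponding system. Then $g$ can be recovered from $gM_{s+1}$ and $B_*$. Define
\[
D_i=\E\,\HH(g\,|\,gJ_i,\ gM_{i+1},\ \mathbf B_{i+1},\dots,\mathbf B_s,B_*),\qquad0\leq i\leq s,
\]
so that $D_s=0$.

The conditioning in $D_{i-1}$ includes $gM_i$. So Corollary~\ref{cor:probe} lets us replace the $t$ systems of $\mathbf B_i$ by cosets, one at a time. Using Lemma~\ref{lem:round}(b), we obtain
\[
D_{i-1}\leq\E\,\HH(g\,|\,gJ_i,\mathbf B_{i+1},\dots,\mathbf B_s,B_*)\leq D_i+\E\,\HH(gM_{i+1}|gJ_i)\leq D_i+2^{-t}\log|M_i:M_{i+1}|.
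\]
Summing over $i$ gives $D_0\leq\frac12$.

Hence for some choice of the random vectors, their tensor product $\Psi$ satisfies $\II(g;B_\Psi)\geq\log|G|-\frac12$. This vector lies in $W=(1\oplus V)^{\otimes n}$, where $n=\gamma(V)+C_0st$. The orbit of a single vector in $W$ spans a space of dimension at most $|W|$. By \ref{E3}, $|W|\geq e^{-1/2}|G|>|G|/2$. Therefore $W\otimes W$ covers $\Irrep(G)$, and $\cov(V)\leq2n$.
\end{proof}

\section{Growth of a Single Tensor Product}\label{sec:growth}

Let $\mathcal M_V$ be the space of functions on $G$ spanned by the matrix coefficients of $V$. Then $\dim\mathcal M_V=|V|$. Also $\mathcal M_{V\otimes W}=\mathcal M_V\mathcal M_W$, where the product of two spaces means the span of pointwise products. We first convert small growth into a statement about information. The argument is Petridis's proof of Pl\"unnecke's inequality \cite{Petridis}, in the linear form used by Lecouvey \cite{Lecouvey}.

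\begin{lem}\label{lem:petridis}
Suppose $|V\otimes W|\leq\kappa|V|$, and let $g\in G$ be uniform. There is side information $Q$ with $\II(g;Q)\leq\log|V|$ such that $\II(g;B_\psi|Q)\leq m\log\kappa$ for every $m$ and every unit vector $\psi\in W^{\otimes m}$.
\end{lem}

\begin{proof}
Let $\kappa_0\leq\kappa$ be the minimum of $\dim(U\mathcal M_W)/\dim U$ over non-zero subspaces $U\leq\mathcal M_V$. The numerator is submodular, so a sum of minimizers is a minimizer. Let $U$ be the largest minimizer. It is translation invariant.

We claim that $\dim(U\mathcal M_WZ)\leq\kappa_0\dim(UZ)$ for every space $Z$ of functions. Suppose we enlarge $Z$ by one function $z$, and let $U'=\{u\in U:uz\in UZ\}$. Then $\dim(UZ)$ increases by $\dim U-\dim U'$. Meanwhile $\dim(U\mathcal M_WZ)$ increases by at most
\[
\dim(U\mathcal M_W)-\dim(U'\mathcal M_W)\leq\kappa_0(\dim U-\dim U').
\]
The claim follows by induction, and it implies $\dim(U\mathcal M_W^m)\leq\kappa^m\dim U$.

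Let $(u_i)$ be an orthonormal basis of $U$. The vectors $(u_i(g))_i$ all have the same norm, by invariance. Let $Q$ be in the corresponding pure state. Its average state is maximally mixed, so $\II(g;Q)=\log\dim U$. The joint states of $Q$ and $B_\psi$ span a space of dimension at most $\dim(U\mathcal M_W^m)$. The result follows from \ref{E3} and the chain rule.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:growth}]
Let $\delta=\varepsilon/(1+\varepsilon)$, and take $g,Q$ from Lemma~\ref{lem:petridis}. Choose $N\trianglelefteq G$ to maximize
\[
\delta\log|G:N|-\HH(gN|Q).
\]
Comparing with $N=G$ gives $(1-\delta)\log|G:N|\leq\II(gN;Q)\leq\log|V|$. This is the required bound on the index. Comparing with any $M\leq N$ normal in $G$ gives
\begin{equation}\label{eq:ignorant}
\HH(gM|gN,Q)\geq\delta\log|N:M|.
\end{equation}

Apply Corollary~\ref{cor:probe} to $W$ and $N$, with $A=1$. By Lemma~\ref{lem:petridis} and \ref{E2},
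\begin{equation}\label{eq:upper}
C_0\log\kappa\geq\E\,\II(g;B_\psi|Q,gN)\geq\E\,\HH(gK|gN,Q).
\end{equation}
It remains to bound the right side below by a multiple of $\E\log|N:K|$.

Put $f(M)=\E\log|M:M\cap K|$. We build a chain $N=N_0>N_1>\dots>N_r=1$ of normal subgroups of $G$. At each step choose $N_j<N_{j-1}$ to maximize
\[
\rho_j=\frac{f(N_{j-1})-f(N_j)}{\ell_j},\qquad\text{where }\ell_j=\log|N_{j-1}:N_j|.
\]
Then $1\geq\rho_1\geq\dots\geq\rho_r\geq0$ and $\sum_j\rho_j\ell_j=f(N)$. Maximality also gives $f(M)-f(N_j)\geq\rho_j\log|M:N_j|$ for all $M\trianglelefteq G$ between $N_j$ and $N_{j-1}$. Let $K_j=KN_j\cap N_{j-1}$. By \eqref{eq:section}, Lemma~\ref{lem:shrink} applies to $K_j/N_j$ with $\rho=\rho_j$.

Write $h_j=\HH(gN_j|gN_{j-1},Q)$ and $T=\log_2(2/\delta)$. If $\rho_j>0$, let $J$ be the intersection of $t=\lceil T/\rho_j\rceil\leq2T/\rho_j$ independent copies of $K_j$. Then $\E\log|J:N_j|\leq\delta\ell_j/2$, so by subadditivity
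\[
h_j\leq t\,\E\,\HH(gK_j|gN_{j-1},Q)+\delta\ell_j/2 .
\]
Thus $\E\,\HH(gK_j|gN_{j-1},Q)\geq\frac{\rho_j}{2T}(h_j-\delta\ell_j/2)$. This holds trivially if $\rho_j=0$.

Since $gN_{j-1}$ determines $gKN_{j-1}$, the chain rule gives
\[
\HH(gK|gN,Q)=\sum_j\HH(gKN_j|gKN_{j-1},Q)\geq\sum_j\HH(gK_j|gN_{j-1},Q).
\]
By \eqref{eq:ignorant}, $h_1+\dots+h_j\geq\delta(\ell_1+\dots+\ell_j)$ for all $j$. As the $\rho_j$ are non-increasing, summation by parts yields $\sum\rho_jh_j\geq\delta\sum\rho_j\ell_j$. Therefore
\[
\E\,\HH(gK|gN,Q)\geq\frac{\delta}{4T}f(N)\geq\frac{c_0\delta}{4T}\log d_N(W).
\]
Together with \eqref{eq:upper}, this proves the theorem with $C(\varepsilon)=4C_0T/(c_0\delta)$.
\end{proof}

\section{Consequences and Sharpness}

The term $\gamma(V)$ in Theorem~\ref{thm:cover} is often easy to evaluate.

\begin{cor}
Let $V$ be a faithful representation of $G$.
\begin{enumerate}[label=(\alph*)]
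\item If $G$ has no non-trivial abelian normal subgroup, then $\cov(V)=O\big(\log|G|\,(\log\log3|G|)^2\big)$.
\item If $V$ is irreducible and primitive, then
\[
\max\big(\beta(V),|Z(G)|-1\big)\leq\cov(V)\leq2|Z(G)|+O\big(\beta(V)(\log\log3|G|)^2\big).
\]
\end{enumerate}
\end{cor}

\begin{proof}
In (a) we have $\gamma(V)=0$ and $\beta(V)\leq\log_2|G|$. In (b) every abelian normal subgroup acts by scalars, so $\gamma(V)=|Z(G)|-1$.
\end{proof}

Part (a) is optimal up to the $\log\log$ factors, as one sees from $G=A_5^m$ with one $3$-dimensional summand for each factor. We finish by showing that the loss in Theorem~\ref{thm:cover} is real.

\begin{prop}\label{prop:sharp}
There are arbitrarily large groups $G$ with faithful representations $V$ such that $\gamma(V)=0$, $\beta(V)=O(1)$ and $\cov(V)=\Omega\big((\log\log|G|)^2\big)$.
\end{prop}

\begin{proof}
Let $\Omega_i=\mathbb F_{2^i}^*$ act on itself by multiplication. Put $L_i=A_5^{\Omega_i}$ and $G_i=L_i\rtimes\Omega_i$. An irreducible $L_i$-representation has a \emph{support} in $\Omega_i$, namely the set of factors acting non-trivially. Let $V_i$ be the sum of the irreducible $G_i$-representations whose $L_i$-constituents each have support inside the complement of some $\mathbb F_2$-hyperplane of $\mathbb F_{2^i}$. Take $G=G_2\times\dots\times G_m$ and $V=V_2\oplus\dots\oplus V_m$. Then $\log\log|G|=O(m)$.

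Each $L_i$ is minimal normal in $G_i$ and has trivial centralizer there. So a normal subgroup $N\trianglelefteq G$ contains $L_i$ whenever it projects non-trivially to $G_i$. It follows that $V$ is faithful and $\gamma(V)=0$. If $i$ is the largest index with $L_i\leq N$, then $\log|N|=O(2^i)$ and $d_N(V)\geq5^{2^{i-1}}$. Hence $\beta(V)=O(1)$.

A covering tensor power must have a constituent with full support in every $\Omega_i$. Each tensor factor contributes at most one hyperplane complement, in a single $\Omega_i$. Fewer than $i$ hyperplanes in $\mathbb F_{2^i}$ share a non-zero vector. Therefore $\cov(V)\geq2+3+\dots+m$.
\end{proof}

\begingroup
\small
\begin{thebibliography}{GGMT25}

\bibitem[AG89]{AG} M. Aschbacher and R. Guralnick. On abelian quotients of primitive groups. \emph{Proc. Amer. Math. Soc.} 107 (1989).

\bibitem[BC24]{BC} A. Bristiel and P. Caputo. Entropy inequalities for random walks and permutations. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 60 (2024).

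\bibitem[CD89]{CD} A. Chermak and A. Delgado. A measuring argument for finite groups. \emph{Proc. Amer. Math. Soc.} 107 (1989).

\bibitem[CHM07]{CHM} M. Christandl, A. Harrow and G. Mitchison. Nonzero Kronecker coefficients and what they tell us about spectra. \emph{Comm. Math. Phys.} 270 (2007).

\bibitem[CHMN15]{CHMN} J. Cossey, Z. Halasi, A. Mar\'oti and H. N. Nguyen. On a conjecture of Gluck. \emph{Math. Z.} 279 (2015).

\bibitem[GGMT25]{GGMT} W. T. Gowers, B. Green, F. Manners and T. Tao. On a conjecture of Marton. \emph{Ann. of Math.} 201 (2025).

\bibitem[GN14]{GengNair} Y. Geng and C. Nair. The capacity region of the two-receiver Gaussian vector broadcast channel with private and common messages. \emph{IEEE Trans. Inform. Theory} 60 (2014).

\bibitem[Gow08]{Gowers} W. T. Gowers. Quasirandom groups. \emph{Combin. Probab. Comput.} 17 (2008).

\bibitem[LaST21]{LaST} M. Larsen, A. Shalev and P. H. Tiep. Representations and tensor product growth. arXiv:2104.11716.

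\bibitem[Lec14]{Lecouvey} C. Lecouvey. Pl\"unnecke and Kneser type theorems for dimension estimates. \emph{Combinatorica} 34 (2014).

\bibitem[LS17]{LuoSellke} S. Luo and M. Sellke. The Saxl conjecture for fourth powers via the semigroup property. \emph{J. Algebraic Combin.} 45 (2017).

\bibitem[LSS17]{LSS} M. Liebeck, G. Schul and A. Shalev. Rapid growth in finite simple groups. \emph{Trans. Amer. Math. Soc.} 369 (2017).

\bibitem[LST21a]{LST1} M. Liebeck, A. Shalev and P. H. Tiep. On the diameters of McKay graphs for finite simple groups. \emph{Israel J. Math.} 241 (2021).

\bibitem[LST21b]{LST2} M. Liebeck, A. Shalev and P. H. Tiep. McKay graphs for alternating and classical groups. \emph{Trans. Amer. Math. Soc.} 374 (2021).

\bibitem[LT24]{LT} M. Larsen and P. H. Tiep. Uniform character bounds for finite classical groups. \emph{Ann. of Math.} 200 (2024).

\bibitem[Pet12]{Petridis} G. Petridis. New proofs of Pl\"unnecke-type estimates for product sets in groups. \emph{Combinatorica} 32 (2012).

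\bibitem[Sel21]{TQR} M. Sellke. Tensor quasi-random groups. arXiv preprint, March 2021.

\bibitem[Sel24]{SellkeSn} M. Sellke. Covering $\mathrm{Irrep}(S_n)$ with tensor products and powers. \emph{Math. Ann.} 388 (2024).

\bibitem[Wil17]{Wilde} M. Wilde. \emph{Quantum Information Theory}. Second edition, Cambridge University Press, 2017.

\end{thebibliography}
\endgroup

\appendix

\section{Alternating Groups}\label{app}

Here we prove that alternative (i) of Lemma~\ref{lem:almostsimple} holds for $S=A_n$ with $n$ large. We identify partitions with irreducible $S_n$-representations and write $\lambda'$ for the conjugate of $\lambda$. Let $M^\alpha$ be the permutation module on the cosets of the Young subgroup of type $\alpha$. Its constituents are the partitions dominating $\alpha$. Put $P=M^{(n-1,1)}$.

We use two simple facts. If $\nu$ is not a rectangle, then it is reducible on $S_{n-1}$, so $\nu\otimes\nu\supseteq P$. If $\dim\lambda>1$, then $\lambda$ is reducible on $S_{n-2}$, since otherwise a transposition would act as a scalar. In that case $\lambda\otimes\lambda$ has a non-trivial constituent $\nu$ with $\nu_1\geq n-2$, and hence $\lambda^{\otimes4}\supseteq P$.

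The first lemma lets us ignore multiplicities.

\begin{lem}\label{lem:mult}
Let $M$ be a transitive permutation module of a finite group. If $W$ contains every irreducible constituent of $M$, then $W^{\otimes4}$ contains $M$.
\end{lem}

\begin{proof}
Let $R$ be the largest multiplicity in $M$, so that $M\subseteq W^{\oplus R}$. The group has at least $R^2$ orbits on pairs of points, and hence at least $R^4$ orbits on triples. So $R^3\langle W^{\otimes3},1\rangle\geq\langle M^{\otimes3},1\rangle\geq R^4$. Thus $W^{\otimes4}\supseteq W^{\oplus R}\supseteq M$.
\end{proof}

The next proof cuts a Young diagram into pieces and uses the semigroup property, following the method of \cite{LuoSellke,SellkeSn}.

\begin{lem}\label{lem:young}
There are absolute constants $t$ and $c>0$ with the following property. For $n$ large and $\lambda\vdash n$ with $\dim\lambda>1$, the power $\lambda^{\otimes t}$ contains all constituents of some $M^\alpha$ with $\dim M^\alpha\geq(\dim\lambda)^c$.
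\end{lem}

\begin{proof}
For $a=2,4,8,\dots$ put $w_a=\max(a,4)$. By the hook length formula, the rectangle with $a$ rows and $w_a$ columns has dimension $((aw_a)!)^{\Omega(1)}$. By Theorem~\ref{thm:simple} we may fix an even $t\geq6$ such that the $t$-th power of each such rectangle covers.

Let $\mathcal S(\lambda)$ be the set of constituents of $\lambda^{\otimes t}$. As $t$ is even, it contains the one-row partition and equals $\mathcal S(\lambda')$. The semigroup property \cite{CHM} gives $\mathcal S(\mu+\nu)\supseteq\mathcal S(\mu)+\mathcal S(\nu)$, where adding partitions merges their lists of columns. So we may repeatedly divide the rows or the columns of $\lambda$ into groups, and choose any member of $\mathcal S$ for each resulting piece. The sum of the choices lies in $\mathcal S(\lambda)$.

Let $h(x)=x\log(en/x)$, which is increasing and subadditive on $[0,n]$. Let $D$ be the number of diagonal cells of $\lambda$. Put
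\[
\Sigma=\sum_{2\leq i\leq D}h(\lambda_i),\qquad\Sigma'=\sum_{2\leq i\leq D}h(\lambda_i').
\]
By the hook length formula, $\dim\lambda$ is at most the multinomial coefficient with parts $\lambda_i-i+1$ and $\lambda_i'-i$ for $i\leq D$. The logarithm of this coefficient is at most $\sum x\log(n/x)$, summed over the parts $x$. For any one part we may use $x\log(n/x)\leq n-x$. This gives
\[
\log\dim\lambda\leq h(\min(\lambda_1,\lambda_1'))+\Sigma+\Sigma'.
\]
Let $q$ be the number of rows of length $1$, and let $k=\min(\lambda_1,q)\leq n/2$. Since $\lambda_1'=q+\lambda_2'$,
\[
\log\dim\lambda\leq h(k)+\Sigma+2\Sigma'+O(\log n).
\]
For each of these four terms, it suffices to find a suitable $\alpha$ with $\log\dim M^\alpha$ at least a constant multiple of that term. The module $P$ handles $\log n$, and conjugation reduces $\Sigma'$ to $\Sigma$.

\emph{The term $h(k)$.} Assume $q\geq1$. The first row and the rows of length $1$ form a hook $\eta=(\lambda_1,1^q)$. Let $P_\eta$ be the natural permutation module of $S_{|\eta|}$. Then $\eta^{\otimes3}\supseteq\eta\otimes P_\eta\supseteq\Lambda^qP_\eta$. The tensor square of $\Lambda^qP_\eta$ contains the permutation module on $q$-subsets. So $\mathcal S(\eta)$ contains $(|\eta|-j,j)$ for all $j\leq k$. Choosing the one-row partition for the rest of $\lambda$, we obtain all constituents of $M^{(n-k,k)}$. Finally $\log\binom nk\geq h(k)/3$.

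\emph{The term $\Sigma$.} If $\lambda_2<4$ then $\Sigma=O(\log n)$, so assume $\lambda_2\geq4$. For $a=2,4,8,\dots$ with $2a-2\leq D$, put $\ell_a=\lambda_{2a-2}\geq w_a$. The rows numbered $2a-2,\dots,4a-3$ have length at most $\ell_a$, so
\[
\Sigma\leq\sum_a2a\,h(\ell_a).
\]
From the $a$ rows numbered $a-1,\dots,2a-2$, cut $p_a=\lfloor\ell_a/w_a\rfloor$ rectangles of width $w_a$. Each has $4m_a$ cells, where $m_a=aw_a/4$. Let $\alpha\vdash n$ have $p_a$ columns of height $m_a$ for each $a$, with all other columns of height $1$.

We claim that every $\nu$ dominating $\alpha$ lies in $\mathcal S(\lambda)$. View each rectangle as a bin of capacity $4m_a$. It suffices to pack the columns of $\nu$ of height at least $2$ into the bins. Columns of height $1$ then fill the unused space and account for the rest of $\lambda$. Place the columns in decreasing order of height. On reaching a column of height $2s\geq2$, the total height of this column and the earlier ones is at most
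\[
2\sum_j(\nu_j'-s)_+\leq2\sum_j(\alpha_j'-s)_+=2\sum_{a:\,m_a>s}p_a(m_a-s),
\]
because $\alpha'$ dominates $\nu'$. So some bin with $m_a>s$ is less than half full. It has room $2m_a>2s$ for the new column, which proves the claim.

Now $\alpha_j\leq n/8$ for $j\geq2$, and $\sum_{j\geq2}\alpha_j\leq n/4$. Hence
\[
\log\dim M^\alpha\geq\sum_{j\geq2}\alpha_j\log\frac{3n}{4\alpha_j}\geq\frac12\sum_{j\geq2}\alpha_j\log\frac{en}{\alpha_j}.
\]
If $j>m_a/2$, then $\alpha_j\leq\sum_{a'\geq a}p_{a'}\leq\ell_a$. The columns of height $m_a$ have $p_am_a/2\geq a\ell_a/16$ cells in such rows $j$. Therefore $\log\dim M^\alpha\geq\sum_aa\,h(\ell_a)/32\geq\Sigma/64$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:almostsimple} for large alternating groups]
Here $T$ is $A_n$ or $S_n$. We first find an ordinary irreducible $T$-representation $X$ with $\dim X\geq\sqrt u$ inside $U$ or $U^{\otimes2}$. If $U$ lifts to $T$, take $X=U$. Otherwise $U$ is a spin representation of a double cover, so $u\geq2^{\lfloor(n-2)/2\rfloor}$ and $U^{\otimes2}$ factors through $T$. Multiplying by a nowhere vanishing matrix coefficient shows that $|U^{\otimes2}|\geq u^2$. Since $T$ has only $e^{O(\sqrt n)}$ irreducibles, a suitable $X$ exists.

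Next we show that a bounded power of $X$ contains the restriction to $T$ of a partition $\lambda$ with $\dim\lambda\geq\dim X$. This is clear unless $T=A_n$ and $X$ is one of the halves $\lambda^\pm$ of a self-conjugate $\lambda$. In that case, removing one or two cells from $\lambda$ gives a partition $\mu$ which is not self-conjugate, with $\dim\mu>1$. Both halves contain its restriction to $A_{|\mu|}$. They therefore share a constituent on $A_{n-2}$, and they share a reducible subrepresentation on $A_{n-4}$.

The dual of $X$ is one of the two halves, so $X\otimes X$ has a non-trivial constituent with an $A_{n-4}$-fixed vector. This is the restriction of a non-rectangular $\nu$ with $\nu_1\geq n-4$. Hence $X^{\otimes4}\supseteq P$, and
\[
X^{\otimes9}\supseteq X\otimes P\otimes P\supseteq\Ind_{A_{n-2}}^{A_n}\big(X|_{A_{n-2}}\big)\supseteq\lambda^+\oplus\lambda^-.
\]

By Lemmas~\ref{lem:young} and~\ref{lem:mult}, a bounded power of $U$ now contains a permutation module $M^\alpha$ of dimension $u^{\Omega(1)}$. This dimension exceeds $1$, so it is at least $n$. The line spanned by a basis vector is a block, and it has at least $\frac12\dim M^\alpha\geq\sqrt{\dim M^\alpha}$ translates under $A_n$.
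\end{proof}

\end{document}
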